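\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\phi}{\varphi}

\title[Power savings in Kuznecov remainders]{Power savings in Kuznecov remainders for almost every metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the remainder in the Kuznecov sum formula improves by a power of the frequency for almost every metric in any conformal class of $C^\nu$ metrics, $\nu\ge 20\dim M$. Power savings follow for the Weyl law, the pointwise Weyl law and sup norms of eigenfunctions. For smooth metrics we obtain any prescribed saving of size $\lambda^{o(1)}$. We also show that the little-$o$ theorem of Kaloshin, Wyman and Xi holds Baire-generically in each conformal class.
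\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Throughout, $M$ is a smooth closed manifold of dimension $n\ge2$, and $\Sigma\subset M$ is a smooth closed embedded submanifold of codimension $k\ge1$. Given a metric $g$, choose a real orthonormal basis of $L^2(M)$ with $\Delta_ge_j=-\lambda_j^2e_j$, and put
\[
 c_j=\int_\Sigma e_j\,dV_\Sigma,\qquad N_\Sigma(\lambda)=\sum_{\lambda_j\le\lambda}c_j^2 .
\]
Zelditch's Kuznecov formula \cite{Z} says that the remainder
\[
 R_\Sigma(\lambda;g)=N_\Sigma(\lambda)-C_\Sigma\lambda^k,\qquad C_\Sigma=(2\pi)^{-k}|\mathbb B^k|\vol_g(\Sigma),
\]
is $O(\lambda^{k-1})$. Here $\mathbb B^k$ is the unit ball in $\R^k$. When $\Sigma$ is a point, this is the pointwise Weyl law.

Since the work of Duistermaat and Guillemin \cite{DG}, general improvements of such remainders have come from the geodesic flow. A unit covector conormal to $\Sigma$ is a \emph{looping direction} if its orbit is again conormal to $\Sigma$ at some positive time, called a \emph{looping time}. Wyman and Xi proved the following.

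\begin{theorem}[{\cite[Theorem 1.4]{WX}}]\label{thm:WX}
Let $g$ be smooth. If there are countably many looping times and the looping directions have measure zero, then $R_\Sigma(\lambda;g)=c+o(\lambda^{k-1})$ for some constant $c$.
\end{theorem}

Chang \cite{Ch} has since removed the constant and the countability assumption. Kaloshin, Wyman and Xi \cite{KWX} showed that the hypotheses hold for a residual set of smooth metrics, which gives a generic improvement with no rate. For points, see also Sogge and Zelditch \cite{SZ}.

The known rates in comparable generality are logarithmic. Canzani and Galkowski gain a logarithm for Kuznecov sums under quantitative dynamical hypotheses \cite{CG1}. In \cite{CG2} they show that, for large $\nu$, a \emph{predominant} $C^\nu$ metric has Weyl remainder $O(\lambda^{n-1}(\log\lambda)^{-1/\Omega})$ for some $\Omega>1$. They also record the long-standing expectation that a typical metric gains a power of $\lambda$.

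\subsection{Statement of results}

We prove that a power is gained, in the Kuznecov formula as well as in the Weyl law. Fix a smooth reference metric $g_*$, with eigenfunctions $e_j^*$ and frequencies $\lambda_j^*$, and let $\nu_0=20n$. For $\sigma>\nu_0$, consider the Gaussian field
\begin{equation}\label{eq:field}
 \phi=\sum_j\bigl(1+(\lambda_j^*)^2\bigr)^{-\sigma/2-n/4}Z_je_j^*,
\end{equation}
where the $Z_j$ are independent standard normal variables. Almost surely $\phi\in C^\nu$ for all integers $\nu<\sigma$. Indeed, for $\sigma'<\sigma$ the field $(1-\Delta_{g_*})^{\sigma'/2}\phi$ has bounded pointwise variance, so it lies in every $L^p$, $p<\infty$, and Sobolev embedding applies. Such random conformal factors are studied in \cite{CJW}.

\begin{theorem}\label{thm:main}
Let $g$ be any $C^{\nu_0}$ metric, fix $\Sigma$, and let $\phi$ be given by \eqref{eq:field}. Almost surely,
\[
 R_\Sigma(\lambda;e^{2\phi}g)=O(\lambda^{k-1-\delta})\qquad\text{for every }\ \delta<\frac{n-1}{2\sigma+1}.
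\]
Almost surely, this also holds uniformly over all one-point sets $\Sigma=\{x\}$.
\end{theorem}

For smooth metrics we can gain any factor that grows more slowly than every power.

\begin{theorem}\label{thm:smooth}
Let $w:[1,\infty)\to[1,\infty)$ be continuous with $w(\lambda)=\lambda^{o(1)}$. There is a Gaussian probability measure on $C^\infty(M)$ such that, for every smooth $g$ and every $\Sigma$, almost every $\phi$ satisfies
\[
 R_\Sigma(\lambda;e^{2\phi}g)=O\bigl(\lambda^{k-1}/w(\lambda)\bigr).
\]
For almost every $\phi$, this also holds uniformly over all one-point sets.
\end{theorem}

A Borel subset of a separable Fr\'echet space is \emph{prevalent} \cite{HSY} if all its translates have full measure for one Borel probability measure. Prevalent sets are dense, and countable intersections of them are prevalent. We parametrize a conformal class by $\phi\mapsto e^{2\phi}g$, and the space of all metrics by $S\mapsto g_*(e^S\cdot,\cdot)$, where $S$ is a $g_*$-symmetric endomorphism of $TM$.

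\begin{corollary}\label{cor:main}
Fix $\Sigma$, an integer $\nu\ge\nu_0$ and $\delta<(n-1)/(2\nu+1)$. A prevalent metric in any conformal class of $C^\nu$ metrics, and a prevalent metric in the space of all $C^\nu$ metrics, satisfies
\begin{align*}
 N_\Sigma(\lambda)&=C_\Sigma\lambda^k+O(\lambda^{k-1-\delta}),\\
 \sum_{\lambda_j\le\lambda}e_j(x)^2&=(2\pi)^{-n}|\mathbb B^n|\lambda^n+O(\lambda^{n-1-\delta})\quad\text{uniformly in }x,\\
 \#\{j:\lambda_j\le\lambda\}&=(2\pi)^{-n}|\mathbb B^n|\vol(M)\lambda^n+O(\lambda^{n-1-\delta}),\\
 c_j^2&=O(\lambda_j^{k-1-\delta}),\qquad \|e_j\|_{L^\infty}^2=O(\lambda_j^{n-1-\delta}).
\end{align*}
The same is true for smooth metrics, with $\lambda^{-\delta}$ replaced by $1/w(\lambda)$.
\end{corollary}

\begin{proof}
Choose $\sigma>\nu$ with $\delta<(n-1)/(2\sigma+1)$. In both parametrizations, multiplying a metric by $e^{2\phi}$ is a translation. The first two estimates define a Borel set, since $N_\Sigma(\lambda)$ is upper semicontinuous in the metric. Theorem \ref{thm:main} holds for every $g$, so this set is prevalent. Integrating the second estimate gives the third, and taking jumps at $\lambda_j$ gives the last line. In the smooth case use Theorem \ref{thm:smooth}.
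\end{proof}

Prevalence and Baire genericity do not imply one another. We therefore also strengthen the main theorem of \cite{KWX} in its own terms, answering the first question posed there. Write $p_g=|\xi|_g^2$, let $H_{p_g}$ be its Hamilton field, and let $\dot N^*\Sigma$ be the conormal bundle without its zero section.

\begin{theorem}\label{thm:baire}
Every conformal class of smooth metrics contains a residual set of metrics $g$ for which no closed geodesic meets $\Sigma$ orthogonally, the map $\exp(\frac12H_{p_g}):\dot N^*\Sigma\to T^*M$ is transversal to $\dot N^*\Sigma$, and $R_\Sigma(\lambda;g)=o(\lambda^{k-1})$.
\end{theorem}

Two limitations should be noted. The submanifold must be chosen before $\phi$, because small distance spheres never have an improved remainder \cite{WX}. Also, our exponent tends to zero as $\nu\to\infty$, and we do not obtain a fixed power for $C^\infty$ metrics; see Section \ref{sec:further}.

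A power saving requires control of waves for times $\lambda^\delta$, far beyond the logarithmic range of semiclassical propagation. We obtain this control without following geodesics for long times. Perturb the conformal factor by nonnegative bumps of width $r$ with Gaussian coefficients $\omega_\mu$, and regard the amplitude for a wave to return to $\Sigma$ as a function of $\omega$. Its Fourier variable $\xi_\mu$ records the time spent in the $\mu$th bump. Thus $\xi_\mu\ge0$, and $\sum\xi_\mu$ is the elapsed time $\tau$.

Now cut the wave leaving $\Sigma$ into $r^{1-n}$ tubes. Each piece spends a definite time in its own tube, and later visits can only add to that time. A given $\xi$ is therefore compatible with only $O(\tau)$ tubes. So the pieces are almost orthogonal, whatever the dynamics.

Eigenfunctions propagated by randomly perturbed operators are studied in \cite{ET,CJT,IV}. In particular, Ingremeau and Vogel \cite{IV} obtain a power saving for sup norms in negative curvature, after conjugating the Laplacian by a random, frequency-dependent, fixed-time propagator. Random bumps at a mesoscopic scale, their threshold size, and a square-root gain from independent tubes all appear there. Our use of positivity is related to Wegner's spectral averaging \cite{We} and to Lloyd's analytic continuation in the random variables \cite{Ll}.

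\subsection{Structure of the paper}

Section \ref{sec:hadamard} collects short-time estimates, uniformly in the metric. Section \ref{sec:pert} introduces the random perturbation and replaces it by a potential. Section \ref{sec:orth} contains the almost orthogonality argument. Theorems \ref{thm:main} and \ref{thm:smooth} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:baire} in Section \ref{sec:baire}. Section \ref{sec:further} discusses what remains open.

\section{Some consequences of the Hadamard parametrix}\label{sec:hadamard}

All $C^l$ and Sobolev norms refer to $g_*$. Let $\mathcal P_D$ be the set of pairs $(g,\Sigma)$ such that $g\ge D^{-1}g_*$, $\|g\|_{C^{\nu_0}}\le D$, and $\Sigma$ has, with respect to $g_*$, a tubular neighborhood of radius $1/D$ and second fundamental form of $C^{\nu_0}$ norm at most $D$. Every pair belongs to some $\mathcal P_D$, and for given $g$ one $D$ serves for all points. The estimates in this section are uniform over $\mathcal P_D$ and over $\lambda\ge1$.

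There is $t_0\in(0,1/10)$, depending only on $D$, such that the normal exponential map identifies the normal vectors $y$ of length $|y|<10t_0$ with a neighborhood of $\Sigma$. This map and its inverse are bounded in $C^{\nu_0-1}$. In these coordinates the distance to $\Sigma$ is $\rho=|y|$, and
\[
 dV_g=\Theta\,dy\,dV_\Sigma,\qquad \Theta\in C^{\nu_0-2},\qquad\Theta|_\Sigma=1.
\]
Put $P=\sqrt{-\Delta_g}$, and let $(u,v)=\int uv\,dV_g$ be the \emph{bilinear} pairing. Define $\delta_\Sigma$ by $(\delta_\Sigma,u)=\int_\Sigma u\,dV_\Sigma$. Since $\delta_\Sigma\in H^{-n}$, the function $N_\Sigma$ has polynomial growth.

We use Hadamard's construction \cite[\S17.4]{H}, centered at $\Sigma$.

\begin{lemma}\label{lem:hadamard}
Let $L=2n+3$. There are bounded functions $a_0=\Theta^{-1/2},a_1,\dots,a_L$, and a function $W(t,x)$ bounded in $C^2([-5t_0,5t_0]\times M)$ with $W(0,\cdot)=0$, with the following property. If $m(s)=\int h(t)\cos(st)\,dt$ with $h\in C_c^\infty([-4t_0,4t_0])$, then
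\begin{equation}\label{eq:hadamard}
 m(P)\delta_\Sigma=\sum_{l=0}^L\frac{a_l}{(2\pi)^k}\int_{\R^k}e^{iy\cdot\xi}m_l(|\xi|)\,d\xi+\int h(t)W(t,\cdot)\,dt,
\end{equation}
where $m_l=(-\frac1{2s}\frac d{ds})^lm$. The terms of the sum are supported in $\{\rho\le4t_0\}$.
\end{lemma}

\begin{proof}
Let $E_l(t,y)$ be the radial distribution on $\R^k$ whose Fourier transform is $(-\partial_z)^l\cos(t\sqrt z)$ at $z=|\xi|^2$. It is supported in $|y|\le|t|$. For $l\ge1$ it has zero Cauchy data, and
\[
 (\partial_t^2-\Delta_y)E_l=lE_{l-1},\qquad 2\nabla_yE_l=-yE_{l-1}.
\]
By the Gauss lemma, for radial $E$ we have
\[
 \Delta_g(aE)=a\Delta_yE+2\Theta^{-1/2}\nabla_y(\Theta^{1/2}a)\cdot\nabla_yE+(\Delta_ga)E .
\]
With $\Box=\partial_t^2-\Delta_g$, it follows that $\Box(a_0E_0)=-(\Delta_ga_0)E_0$ and
\[
 \Box(a_lE_l)=\Theta^{-1/2}\bigl[(l+y\cdot\nabla_y)(\Theta^{1/2}a_l)\bigr]E_{l-1}-(\Delta_ga_l)E_l\qquad(l\ge1).
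\]
Define
\[
 a_l(y)=\Theta(y)^{-1/2}\int_0^1u^{l-1}(\Theta^{1/2}\Delta_ga_{l-1})(uy)\,du\ \in C^{\nu_0-2-2l}.
\]
This regularity is enough for all the products above, and the sum telescopes. Thus $W=\cos(tP)\delta_\Sigma-\sum_{l\le L}a_lE_l$ has zero Cauchy data and solves $\Box W=(\Delta_ga_L)E_L$.

For $|t|\le1$ we have $|\partial_t^l\widehat E_L|\lesssim(1+|\xi|)^{l-L}$, so the right side of this equation is bounded in $C^{n+2}$. Energy estimates bound $\partial_t^lW$ in $C_tH^{n+3-l}$ for $l\le2$, and Sobolev embedding bounds $W$ in $C^2$. Integration against $h$ gives \eqref{eq:hadamard}.
\end{proof}

We apply this to two multipliers. For the first, fix an even real $\chi\in C_c^\infty([-4t_0,4t_0])$ equal to $1$ on $[-2t_0,2t_0]$, and put
\[
 \vartheta(s)=\frac12-\frac1{2\pi}\int\chi(t)\frac{\sin st}{t}\,dt .
\]
Then $\vartheta'$ is Schwartz, and $\vartheta-\mathbf 1_{(-\infty,0]}$ is rapidly decreasing and odd away from $0$.

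For the second, fix $\beta\ge0$ in $C_c^\infty([t_0/2,3t_0/2])$, symmetric about $t_0$, and write
\[
 B(s)=\int\beta(t)e^{-ist}\,dt=e^{-it_0s}b(s).
\]
The function $b$ is real, and we normalize so that $\int b^2=1$. The Fourier transform of $b^2$ is supported in $[-t_0,t_0]$, so Poisson summation gives
\begin{equation}\label{eq:poisson}
 \sum_{m\in\mathbb Z}b(s-m)^2=1 .
\end{equation}
Finally, define the outgoing wave
\[
 f=\Theta^{-1/2}\rho^{-(k-1)/2}\beta(\rho)e^{i\lambda\rho},\qquad \|f\|_{L^2}\lesssim1.
\]
Part (ii) below is a form of the usual reproducing formula for spectral clusters \cite[Chapter 5]{So}.

\begin{lemma}\label{lem:short}
With $\kappa=(2\pi)^{-(k-1)/2}e^{-i(k-1)\pi/4}$, we have
\begin{enumerate}
\item[(i)] $\sum_j\vartheta(\lambda_j-\lambda)c_j^2=C_\Sigma\lambda^k+O(\lambda^{k-2})$;
\item[(ii)] $B(P-\lambda)\delta_\Sigma=\kappa\lambda^{(k-1)/2}\bigl(f+O_{L^2}(\lambda^{-1/2})\bigr)$;
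\item[(iii)] $\sum_{|\lambda_j-\lambda|\le1}c_j^2\lesssim\lambda^{k-1}$ and $|R_\Sigma(\lambda;g)|\lesssim\lambda^{k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) take $h=\chi(t)\sin(\lambda t)/(\pi t)$, so that $m(s)=\vartheta(s-\lambda)-\vartheta(s+\lambda)$. For (ii) take $h=2\beta(t)e^{i\lambda t}$, so that $m(s)=B(s-\lambda)+B(-s-\lambda)$. In both cases the second term is negligible for $s\ge0$. Moreover,
\begin{equation}\label{eq:ml}
 |m_l(s)|\le C_N\lambda^{-l}(1+|s-\lambda|)^{-N}\qquad(s\ge0,\ l\ge1).
\end{equation}
Near $s=0$ this uses that $m$ is even and that its derivatives there are $O(\lambda^{-\infty})$.

To prove (i), integrate \eqref{eq:hadamard} over $\Sigma$. The term $l=0$ gives $C_\Sigma\lambda^k+O(\lambda^{k-2})$, by the oddness noted above. The terms $l\ge1$ are $O(\lambda^{k-2})$ by \eqref{eq:ml}. Since $W/t$ is $C^1$, the last term is $O(\lambda^{-1})$.

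In (ii), the terms $l\ge1$ have norm $O(\lambda^{(k-3)/2})$ by Plancherel's theorem, and the last term is $O(\lambda^{-2})$. For $l=0$ use polar coordinates and the formula
\[
 \int_{S^{k-1}}e^{iuv_1}\,dv=(2\pi/u)^{(k-1)/2}\Bigl(2\cos\bigl(u-\tfrac{(k-1)\pi}4\bigr)+O\bigl((1+u)^{-1}\bigr)\Bigr),\quad u>0.
\]
Since $\int B(s)e^{\pm is\rho}ds=2\pi\beta(\pm\rho)$ and $\beta(-\rho)=0$, this term equals
\[
 \kappa\lambda^{(k-1)/2}\Bigl(f+O\bigl(\rho^{-(k-1)/2}(1+\lambda\rho)^{-1}\bigr)\Bigr).
\]
The error inside the bracket has $L^2$ norm $O(\lambda^{-1/2})$.

Taking norms in (ii) and using $b(0)>0$ gives the first bound in (iii). Together with (i), this gives the second.
\end{proof}

\section{A random conformal perturbation}\label{sec:pert}

\subsection{The perturbation at one frequency}

Fix parameters
\begin{equation}\label{eq:param}
 \theta>0,\qquad 0<\eta\le\tfrac1{100},\qquad \theta(\nu_0+\tfrac12)+\eta<1 .
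\end{equation}
For large $\Lambda$, put
\[
 r=\Lambda^{-\theta},\qquad T=r^{-(n-1)/2}.
\]
Note that $\theta<1/40$ and $T\le\Lambda^{1/40}$. Take a maximal $r/2$-separated set in $(M,g_*)$, and a partition of unity $(V_\mu)_{\mu\in I}$ subordinate to the balls of radius $r$ about its points, with
\[
 V_\mu\ge0,\qquad\sum_\mu V_\mu=1,\qquad\|V_\mu\|_{C^l}\le C_lr^{-l}.
\]
The supports have bounded overlap, and $|I|\lesssim r^{-n}$. With independent standard normal variables $Z_\mu$, set
\[
 \phi_\Lambda=\Lambda^{\eta-1}r^{-1/2}\sum_{\mu\in I}Z_\mu V_\mu .
\]
This field does not depend on $g$ or $\Sigma$, and
\begin{equation}\label{eq:size}
 \|\phi_\Lambda\|_{C^l}\le C_l\Lambda^{\eta-1+\theta(l+1/2)}\max_\mu|Z_\mu| .
\end{equation}
Hence, outside an event of probability $O(\Lambda^{-\infty})$, the function $\phi=\phi_\Lambda$ satisfies
\begin{equation}\label{eq:good}
 \|\phi\|_{C^{\nu_0}}\le1,\qquad\|\phi\|_{C^5}\le\Lambda^{-5/6}.
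\end{equation}
If $(g,\Sigma)\in\mathcal P_D$ and \eqref{eq:good} holds, the pairs $(e^{2u\phi}g,\Sigma)$ with $|u|\le1$ lie in a fixed class $\mathcal P_{D'}$. From now on $t_0$, $\chi$ and $\beta$ are those chosen for $D'$.

We write $\lambda\asymp\Lambda$ if $\lambda\in[\Lambda/K,K\Lambda]$, where $K$ is arbitrary but fixed. Following \cite{EKY}, we write $X\prec Y$ if
\[
 \PP(X>\Lambda^\epsilon Y)=O(\Lambda^{-\infty})\qquad\text{for every }\epsilon>0,
\]
uniformly in $(g,\Sigma)\in\mathcal P_D$, in $\lambda\asymp\Lambda$ and in the other parameters present. Such bounds survive a maximum over polynomially many parameter values.

\subsection{Replacing the perturbation by a potential}

Let $\gamma_x$ be the unit speed normal $g$-geodesic from $\Sigma$ to $x$. With $f$ formed from the unperturbed metric $g$, define
\[
 H=\frac{-\Delta_g-\lambda^2}{2\lambda}-\lambda\phi,\qquad f^\phi=e^{i\lambda\Phi}f,\qquad\Phi(x)=\int_0^{\rho(x)}\phi(\gamma_x(t))\,dt .
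\]
Both $H$ and $\Phi$ are affine in $\phi$, which is the purpose of the next lemma.

\begin{lemma}\label{lem:model}
Assume \eqref{eq:good} and $\lambda\asymp\Lambda$. Let $G$ be a Schwartz function with
\begin{equation}\label{eq:G}
 |G|\lesssim1,\qquad(1+s^2)^2(|G|+|G'|+|G''|)\lesssim\Lambda^{1/6}.
\end{equation}
Let $\lambda_j$ and $c_j$ be those of $\tilde g=e^{2\phi}g$, and put $s_j=\lambda_j-\lambda$. Then
\begin{align}
 \sum_jG(s_j)B(s_j)^2c_j^2&=\kappa^2\lambda^{k-1}\bigl((G(H)f^\phi,f^\phi)+O(\Lambda^{-1/2})\bigr),\label{eq:model1}\\
 \sum_j|G(s_j)B(s_j)|^2c_j^2&=|\kappa|^2\lambda^{k-1}\bigl(\|G(H)f^\phi\|^2+O(\Lambda^{-1/2})\bigr).\label{eq:model2}
\end{align}
\end{lemma}

\begin{proof}
Tildes denote objects formed from $\tilde g$. Multiplication by $e^{n\phi/2}$ is a unitary map $U:L^2(\tilde g)\to L^2(g)$, and it preserves the bilinear pairing. Put
\[
 v=\kappa^{-1}\lambda^{-(k-1)/2}B(\tilde P-\lambda)\tilde\delta_\Sigma .
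\]
The two sums are $\kappa^2\lambda^{k-1}(G(\tilde P-\lambda)v,v)$ and $|\kappa|^2\lambda^{k-1}\|G(\tilde P-\lambda)v\|^2$. It is therefore enough to prove
\begin{equation}\label{eq:twoapprox}
 \|Uv-f^\phi\|+\|UG(\tilde P-\lambda)v-G(H)Uv\|\lesssim\Lambda^{-1/2}.
\end{equation}

Let $\varepsilon=\Lambda^{-5/6}$. The metrics $e^{2u\phi/\varepsilon}g$, $|u|\le\varepsilon$, are bounded in $C^5$ jointly in $(u,x)$. Their normal exponential maps and the inverse maps are then jointly bounded in $C^4$. Taylor's theorem in $u$ and the first variation formula for length give
\[
 \tilde\rho=\rho+\Phi+O(\varepsilon^2),\qquad\tilde\Theta=\Theta+O(\varepsilon)\qquad\text{on }\{t_0/4\le\rho\le2t_0\}.
\]
This region contains the supports of $f$ and $\tilde f$. Thus $\|U\tilde f-f^\phi\|\lesssim\varepsilon+\lambda\varepsilon^2\lesssim\Lambda^{-2/3}$. Lemma \ref{lem:short}(ii) now bounds the first term in \eqref{eq:twoapprox}.

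For the second term, put $\tilde H=U(\tilde P^2-\lambda^2)U^{-1}/2\lambda$. The conformal change formula reads
\[
 U\tilde P^2U^{-1}=e^{-\phi}(-\Delta_g+q)e^{-\phi},\qquad q=e^{-(n-2)\phi/2}\Delta_g\bigl(e^{(n-2)\phi/2}\bigr).
\]
Consequently $\tilde H-i=e^{-\phi}(H-i+q_1)e^{-\phi}$, where
\[
 q_1=\frac q{2\lambda}-\frac\lambda2(e^{2\phi}-1-2\phi)-i(e^{2\phi}-1)=O(\Lambda^{-2/3}).
\]
It follows that $\|(\tilde H-i)^{-1}-(H-i)^{-1}\|\lesssim\Lambda^{-2/3}$. Hence the $l$th powers of the Cayley transforms of $\tilde H$ and $H$ differ by $O(|l|\Lambda^{-2/3})$, for $l\in\mathbb Z$. As a function of $(s+i)/(s-i)$ on the unit circle, $G$ has $C^2$ norm $O(\Lambda^{1/6})$ by \eqref{eq:G}. Its Fourier coefficients therefore satisfy $\sum|lG_l|\lesssim\Lambda^{1/6}$, and we obtain
\[
 \|G(\tilde H)-G(H)\|\lesssim\Lambda^{-1/2}.
\]
Finally, the eigenvalues of $\tilde H$ are $s_j+s_j^2/2\lambda$. By Lemma \ref{lem:short}(iii),
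\[
 \|G(\tilde H)Uv-UG(\tilde P-\lambda)v\|^2\lesssim\|G'\|_\infty^2\lambda^{-1-k}\sum_js_j^4b(s_j)^2c_j^2\lesssim\Lambda^{-5/3}.
\]
This proves \eqref{eq:twoapprox}.
\end{proof}

\section{Returning waves are almost orthogonal}\label{sec:orth}

The following is the main estimate of the paper. No approximation of the propagator is made in its proof, so it is not restricted to logarithmic times.

\begin{proposition}\label{prop:orth}
Let $\phi=\phi_\Lambda$, $\lambda\asymp\Lambda$ and $1\le\tau\le T$. Let $G(s)=\int_0^\tau h(t)e^{-ist}dt$, where $h$ is deterministic and $\|h\|_{L^1}\lesssim1$. If $\|G(H)f^\phi\|\prec Y$ for a deterministic $Y\ge T^{-1}$, then
\[
 |(G(H)f^\phi,f^\phi)|\prec\tau^{1/2}T^{-1}Y .
\]
\end{proposition}

We first isolate the probabilistic part. Let $\omega\in\R^I$ have independent centered normal coordinates of variance $A^2$, and write $\|\cdot\|_p$ for the norm of $L^p(\PP)$. Let $I_1,\dots,I_Q$ be subsets of $I$ of cardinality at most $S$, with no index in more than $C_0$ of them. Given $0<c\le\tau'$, put
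\[
 \ell_\alpha(\xi)=\sum_{\mu\in I_\alpha}\xi_\mu,\qquad
 \mathcal K_\alpha(\tau')=\Bigl\{\xi\in[0,\infty)^I:\ \sum_\mu\xi_\mu\le\tau',\ \ell_\alpha(\xi)\ge c\Bigr\}.
\]

\begin{lemma}\label{lem:gauss}
Let $F_1,\dots,F_Q$ be entire functions on $\mathbb C^I$ with
\begin{equation}\label{eq:PW}
 |F_\alpha(\omega)|\le C_1\exp\sup_{\xi\in\mathcal K_\alpha(\tau')}(-\xi\cdot\operatorname{Im}\omega).
\end{equation}
Put $F=\sum F_\alpha$ and $\Gamma=(\sum|F_\alpha|^2)^{1/2}$. For every integer $p\ge1$,
\[
 \|F\|_{2p}\le J^{1/2}\|\Gamma\|_{2p}+C_1Q\bigl((1+J^{1/2})\varepsilon\bigr)^{1/p},
\]
where $J=2pC_0\tau'/c$ and $\varepsilon^2=2Q\exp(-c^2A^2/8S)$.
\end{lemma}

\begin{proof}
By the Paley--Wiener--Schwartz theorem \cite[Theorem 7.3.1]{H}, \eqref{eq:PW} implies that the Fourier transform of $F_\alpha|_{\R^I}$ is supported in the compact convex set $\mathcal K_\alpha(\tau')$. All these sets lie in the positive orthant. Hence the Fourier transform of $F_\alpha F^{p-1}$ is supported in $\mathcal K_\alpha(p\tau')$.

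Let $\psi$ be the square root of the density of $\omega$. For the unitary Fourier transform, $|\widehat\psi|^2$ is the density of independent centered normal variables of variance $1/(4A^2)$. Define $\psi_0$ by $\widehat\psi_0=\mathbf 1_{\mathcal Z}\widehat\psi$, where
\[
 \mathcal Z=\{\zeta\in\R^I:|\ell_\alpha(\zeta)|\le c/4\text{ for all }\alpha\}.
\]
Each $\ell_\alpha(\zeta)$ has variance at most $S/(4A^2)$. The Gaussian tail bound therefore gives $\|\psi-\psi_0\|_{L^2(d\omega)}\le\varepsilon$.

The Fourier transform of $F_\alpha F^{p-1}\psi_0$ is supported in $\mathcal K_\alpha(p\tau')+\mathcal Z$. We claim that no point lies in more than $J$ of these sets. Write a point of one of them as $\xi+\zeta$, with $\xi_\mu\ge0$, $\sum\xi_\mu\le p\tau'$ and $\zeta\in\mathcal Z$. If it lies in the set with index $\alpha$, then $\ell_\alpha(\xi+\zeta)\ge3c/4$, and so $\ell_\alpha(\xi)\ge c/2$. Since every $\ell_\alpha(\xi)$ is nonnegative and $\sum_\alpha\ell_\alpha(\xi)\le C_0p\tau'$, the claim follows.

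Plancherel's theorem and the Cauchy--Schwarz inequality now give
\[
 \|F^p\psi_0\|_{L^2(d\omega)}\le J^{1/2}\|\Gamma F^{p-1}\psi_0\|_{L^2(d\omega)}.
\]
On $\R^I$ both $|F|$ and $\Gamma$ are at most $C_1Q$. Replacing $\psi_0$ by $\psi$ and using H\"older's inequality, we get
\[
 \|F\|_{2p}^p\le J^{1/2}\|\Gamma\|_{2p}\|F\|_{2p}^{p-1}+(1+J^{1/2})(C_1Q)^p\varepsilon .
\]
To finish, note that $x^p\le ax^{p-1}+a'$ implies $x\le a+(a')^{1/p}$ for nonnegative numbers.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:orth}]
Write $\lambda\phi_\Lambda=\sum\omega_\mu V_\mu$. The $\omega_\mu$ have standard deviation $A=\lambda\Lambda^{\eta-1}r^{-1/2}$, and
\[
 H=H_0-\sum_\mu\omega_\mu V_\mu,\qquad f^\phi=e^{i\omega\cdot X}f,\qquad X_\mu(x)=\int_0^{\rho(x)}V_\mu(\gamma_x(t))\,dt .
\]
Here $H_0$ is self-adjoint, and neither $H_0$, $f$ nor $X$ depends on $\omega$. We have $X_\mu\ge0$ and $\sum X_\mu=\rho$.

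\emph{The tubes.} The unit normal bundle of $\Sigma$ has dimension $n-1$. Choose a maximal $r$-separated set $\{v_\alpha\}$ in it, and a Borel partition into sets $\mathcal U_\alpha\subset B(v_\alpha,r)$. There are $Q\lesssim r^{1-n}$ of these. Let $f_\alpha$ be the restriction of $f$ to the points $\exp(\rho v)$ with $v\in\mathcal U_\alpha$. The $f_\alpha$ live on disjoint sets, and
\[
 f=\sum_\alpha f_\alpha,\qquad\|f_\alpha\|^2\lesssim r^{n-1}=T^{-2}.
\]
Let $I_\alpha$ consist of those $\mu$ for which $\supp V_\mu$ meets
\[
 \{\exp(tv):v\in\mathcal U_\alpha,\ t_0/4\le t\le t_0/2\}.
\]
This set lies within $O(r)$ of a geodesic arc, so $|I_\alpha|\le S$ with $S\lesssim r^{-1}$. The map $\exp(tv)\mapsto v$ is Lipschitz on $\{t_0/8\le\rho\le t_0\}$, so each $\mu$ belongs to boundedly many $I_\alpha$. Since $\sum V_\mu=1$ and $\rho\ge t_0/2$ on $\supp f$,
\begin{equation}\label{eq:own}
 \ell_\alpha(X(x))\ge c:=t_0/4\qquad\text{whenever }f_\alpha(x)\ne0 .
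\end{equation}

\emph{Analytic continuation.} Define
\[
 F_\alpha(\omega)=\int_0^\tau h(t)\bigl(e^{-itH}(e^{i\omega\cdot X}f_\alpha),\,e^{i\omega\cdot X}f\bigr)\,dt ,
\]
so that $F=\sum F_\alpha=(G(H)f^\phi,f^\phi)$. The perturbation of $H_0$ is bounded and the pairing is bilinear, so $F_\alpha$ is entire. For complex $\omega$ and $u(t)=e^{-itH}u_0$,
\[
 \frac d{dt}\|u\|^2=2\sum_\mu(-\operatorname{Im}\omega_\mu)\int V_\mu|u|^2\,dV_g\le2\max_\mu(-\operatorname{Im}\omega_\mu)\|u\|^2 .
\]
Thus $\|e^{-itH}\|\le\exp\bigl(t\max_\mu(-\operatorname{Im}\omega_\mu)\bigr)$ for $t\ge0$. It follows that $|F_\alpha(\omega)|\lesssim\exp\sup(-\xi\cdot\operatorname{Im}\omega)$, the supremum being over the vectors
\[
 \xi=t\mathbf e_\mu+X(x)+X(x'),\qquad 0\le t\le\tau,\quad\mu\in I,\quad f_\alpha(x)\ne0,\quad f(x')\ne0,
\]
where $\mathbf e_\mu$ is a coordinate vector. By \eqref{eq:own} and $3t_0\le\tau$, all of them lie in $\mathcal K_\alpha(2\tau)$. So Lemma \ref{lem:gauss} applies with $\tau'=2\tau$. As $A^2/S\gtrsim\Lambda^{2\eta}$, its error term is $O(\Lambda^{-\infty})$.

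\emph{The square function.} For real $\omega$, the operator $H$ is real and self-adjoint. Hence $F_\alpha=(e^{i\omega\cdot X}f_\alpha,G(H)f^\phi)$. Because the $f_\alpha$ live on disjoint sets,
\[
 \Gamma\lesssim T^{-1}\|G(H)f^\phi\| .
\]
Since $\|G(H)f^\phi\|\lesssim1$ for every real $\omega$, the hypothesis implies $\|\Gamma\|_{2p}\le C_{p,\epsilon}\Lambda^\epsilon T^{-1}Y$. The lemma then gives $\|F\|_{2p}\le C_{p,\epsilon}\Lambda^\epsilon\tau^{1/2}T^{-1}Y$ for all $p$ and $\epsilon$. Markov's inequality completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:smooth}}\label{sec:proof}

Both theorems follow from an estimate on one dyadic range of frequencies.

\begin{proposition}\label{prop:dyadic}
Assume \eqref{eq:param}. Uniformly over $(g,\Sigma)\in\mathcal P_D$,
\[
 \sup_{\Lambda\le\lambda\le2\Lambda}|R_\Sigma(\lambda;e^{2\phi_\Lambda}g)|\prec\Lambda^{k-1-(n-1)\theta/2}.
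\]
For one-point sets $\Sigma=\{x\}$, the supremum may also be taken over $x\in M$.
\end{proposition}

We deduce the theorems first and prove the proposition afterwards. In both deductions, the statement about points is obtained by the same argument from the last sentence of the proposition.

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to treat one $\delta\in(0,(n-1)/(2\sigma+1))$. Choose $\theta>2\delta/(n-1)$ and $0<\eta\le1/100$ with $\theta(\sigma+\frac12)+\eta<1$. Then \eqref{eq:param} holds.

The field \eqref{eq:field} is the standard Gaussian series of the Hilbert space $H^{\sigma+n/2}$. By bounded overlap,
\[
 \Bigl\|\sum_\mu z_\mu V_\mu\Bigr\|_{H^l}\lesssim r^{n/2-l}|z|
\]
for integers $l\ge0$, and by interpolation for all real $l\ge0$. The linear map $(Z_\mu)\mapsto\phi_\Lambda$ from $\R^I$ to $H^{\sigma+n/2}$ therefore has norm $O(\Lambda^{\eta-1+\theta(\sigma+1/2)})$, which is at most $1$ for large $\Lambda$. So the covariance of $\phi_\Lambda$ is dominated by that of the component of $\phi$ in $\operatorname{span}\{V_\mu\}$. It follows that $\phi$ has the same law as $\phi'+\phi_\Lambda$, for a Gaussian field $\phi'$ independent of $\phi_\Lambda$.

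Fix $D_0$. If $\|\phi'+\phi_\Lambda\|_{C^{\nu_0}}\le D_0$ and $\phi_\Lambda$ satisfies \eqref{eq:good}, then $\|\phi'\|_{C^{\nu_0}}\le D_0+1$. In that case $(e^{2\phi'}g,\Sigma)$ lies in a class $\mathcal P_D$ independent of $\Lambda$. Conditioning on $\phi'$ and applying Proposition \ref{prop:dyadic}, we obtain
\[
 \PP\Bigl(\|\phi\|_{C^{\nu_0}}\le D_0,\ \sup_{\Lambda\le\lambda\le2\Lambda}|R_\Sigma(\lambda;e^{2\phi}g)|>\Lambda^{k-1-\delta}\Bigr)=O(\Lambda^{-\infty}).
\]
Apply the Borel--Cantelli lemma over dyadic $\Lambda$, and let $D_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
For each integer $l\ge\nu_0$, let $\phi_\Lambda^l$ be the field with $\theta=1/(4l)$ and $\eta=1/100$. By \eqref{eq:size}, Proposition \ref{prop:dyadic} and the assumption on $w$, there is a sequence $\Lambda_l\uparrow\infty$ such that the following hold for $\Lambda\ge\Lambda_l$:
\begin{enumerate}
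\item $\mathbb E\|\phi_\Lambda^l\|_{C^l}\le\Lambda^{-1/2}$;
\item for each $(g,\Sigma)\in\mathcal P_l$, with probability at least $1-\Lambda^{-1}$,
\[
 |R_\Sigma(\lambda;e^{2\phi_\Lambda^l}g)|\le\lambda^{k-1}/w(\lambda)\qquad\text{for all }\lambda\in[\Lambda,2\Lambda].
\]
\end{enumerate}
Put $l(\Lambda)=l$ for $\Lambda_l\le\Lambda<\Lambda_{l+1}$. Let $\phi=\sum\phi_\Lambda^{l(\Lambda)}$, summed over dyadic $\Lambda\ge\Lambda_{\nu_0}$ with independent terms. By (1), this series almost surely converges absolutely in every $C^l$.

Fix $(g,\Sigma)$ and $D_0$, and consider the event $\sum\|\phi_\Lambda^{l(\Lambda)}\|_{C^{\nu_0}}\le D_0$. On this event, the metric obtained by omitting the term with index $\Lambda$ forms with $\Sigma$ a pair in $\mathcal P_{l(\Lambda)}$, once $\Lambda$ is large. Condition on all the other terms and apply (2). The probability that the event occurs and the estimate fails on $[\Lambda,2\Lambda]$ is at most $\Lambda^{-1}$. We conclude as before.
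\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dyadic}]
Let $\lambda_j$, $c_j$ and $R_\Sigma$ refer to $e^{2\phi_\Lambda}g$. All deterministic estimates below are made on the event \eqref{eq:good}. For $0\le a\le1$, consider the statement
\[
 \mathsf S(a):\qquad\sup_{\Lambda/K\le\lambda\le K\Lambda}|R_\Sigma(\lambda)|\prec\Lambda^{k-1}T^{-a}\quad\text{for every fixed }K .
\]
Lemma \ref{lem:short}(iii) gives $\mathsf S(0)$. We will show that $\mathsf S(a)$ implies $\mathsf S((1+a)/2)$. Iteration then gives $\mathsf S(a)$ with $a$ arbitrarily close to $1$, and hence $\mathsf S(1)$, which contains the first assertion. So assume $\mathsf S(a)$.

\emph{Step 1: one time scale.} Let $\Psi(s)=\int h(t)e^{-ist}dt$, with $h$ in a bounded subset of $C_c^\infty([2t_0,8t_0])$. We claim that, for $1\le\tau\le T$ and $\lambda\asymp\Lambda$,
\begin{equation}\label{eq:onescale}
 \Bigl|\sum_j\Psi(\tau(\lambda_j-\lambda))c_j^2\Bigr|\prec\Lambda^{k-1}T^{-(1+a)/2}.
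\end{equation}
Divide $[\lambda/2,2\lambda]$ into intervals of length about $1/\tau$ and apply $\mathsf S(a)$ at their endpoints. Outside this range use Lemma \ref{lem:short}(iii). Since $\Psi$ decays rapidly, we find
\begin{equation}\label{eq:window}
 \sum_j|\Psi(\tau(\lambda_j-\lambda))|^2c_j^2\prec\Lambda^{k-1}(\tau^{-1}+T^{-a}).
\end{equation}

Now insert $1=\sum_mb(\lambda_j-\lambda-m)^2$, from \eqref{eq:poisson}, into the sum in \eqref{eq:onescale}. Let $0<\epsilon\le1/100$. The terms with $|m|>\Lambda^\epsilon$ contribute $O(\Lambda^{-\infty})$, again by rapid decay and Lemma \ref{lem:short}(iii). For $|m|\le\Lambda^\epsilon$, the $m$th term is
\[
 \sum_jG(s_j)B(s_j)^2c_j^2,\qquad s_j=\lambda_j-\lambda-m,\qquad G(s)=e^{2it_0s}\Psi(\tau(s+m)).
\]
The function $G$ satisfies \eqref{eq:G}, because $\tau^2(1+|m|)^4\lesssim\Lambda^{1/6}$. It also has the form required in Proposition \ref{prop:orth}, because the times it involves lie in $[2t_0\tau-2t_0,\,8t_0\tau]\subset[0,\tau]$.

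Form $H$ and $f^\phi$ at the frequency $\lambda+m$. By \eqref{eq:model2} and \eqref{eq:window}, we have $\|G(H)f^\phi\|^2\prec\tau^{-1}+T^{-a}$. Proposition \ref{prop:orth} then gives
\[
 |(G(H)f^\phi,f^\phi)|\prec T^{-1}(1+\tau T^{-a})^{1/2}\le2T^{-(1+a)/2}.
\]
Apply \eqref{eq:model1}, whose error is acceptable since $T\le\Lambda^{1/40}$, and sum over $m$. As $\epsilon$ is arbitrary, this proves \eqref{eq:onescale}.

\emph{Step 2: the Tauberian argument.} Choose a Schwartz function
\[
 \zeta(s)=\int z(t)e^{-ist}dt\ \ge\ |\vartheta(s)-\mathbf 1_{(-\infty,0]}(s)|,\qquad z\in C_c^\infty([-2t_0,2t_0]).
\]
For example, take a nonnegative function with this Fourier support that is at least $1$ on $[0,1]$, and sum its integer translates with suitable rapidly decreasing weights. Let $T_1\in(T/2,T]$ be a power of $2$. Then
\[
 \Bigl|N_\Sigma(\lambda)-\sum_j\vartheta(T_1(\lambda_j-\lambda))c_j^2\Bigr|\le\sum_j\zeta(T_1(\lambda_j-\lambda))c_j^2 .
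\]
Below, $\tau$ runs over $1,2,4,\dots,T_1/2$. The function $\chi_1(t)=\chi(t/2)-\chi(t)$ is supported in $2t_0\le|t|\le8t_0$, and
\begin{align*}
 \vartheta(T_1s)&=\vartheta(s)+\sum_\tau\int\frac{\chi_1(t)}{2\pi it}\,e^{-i\tau st}\,dt,\\
 \zeta(T_1s)&=\frac1{T_1}\int z\Bigl(\frac t{T_1}\Bigr)\chi(t)e^{-ist}\,dt+\sum_\tau\frac\tau{T_1}\int z\Bigl(\frac{\tau t}{T_1}\Bigr)\chi_1(t)e^{-i\tau st}\,dt .
\end{align*}
Each of the $O(\log\Lambda)$ terms indexed by $\tau$ has the form $2\operatorname{Re}\Psi(\tau s)$, with $\Psi$ as in Step 1. The term $\vartheta(s)$ contributes $C_\Sigma\lambda^k+O(\Lambda^{k-2})$ by Lemma \ref{lem:short}(i). The first term of $\zeta(T_1s)$ contributes $O(\Lambda^{k-1}/T)$ by Lemma \ref{lem:short}(iii). Therefore
\[
 |R_\Sigma(\lambda)|\prec\Lambda^{k-1}T^{-(1+a)/2}\qquad\text{for each }\lambda\asymp\Lambda .
\]
Apply this on a grid of mesh $\Lambda^{-1}$. Since $N_\Sigma$ is monotone, passing to the remaining $\lambda$ costs $O(\Lambda^{k-2})$. This proves $\mathsf S((1+a)/2)$.

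\emph{Step 3: uniformity over points.} Elliptic regularity gives $\|e_j\|_{C^1}\lesssim(1+\lambda_j)^{n+1}$, and there are $O(\Lambda^n)$ frequencies below $2\Lambda$. So $x\mapsto R_{\{x\}}(\lambda)$ has Lipschitz constant $O(\Lambda^{3n+2})$ for $\lambda\le2\Lambda$. A union bound over a $\Lambda^{-3n-3}$-net in $M$ gives the last assertion.
\end{proof}

\section{Generic metrics in a conformal class}\label{sec:baire}

This section is independent of the probabilistic argument. As in \cite{KWX} and \cite[Appendix B]{BCS}, we first remove the closed normal geodesics and then obtain transversality; see also \cite{BG} for generic nondegeneracy among all metrics. Conformal perturbations suffice for both steps, provided each closed geodesic is considered with its minimal period.

Fix a smooth metric $g$. For $\phi\in C^\infty(M)$, let $p=p_{e^{2\phi}g}$ and $\mathcal F_\phi=\exp(\frac12H_p)$. For $z\in\dot N^*\Sigma$, let $\gamma:[0,1]\to M$ be the geodesic with initial covector $z$. Call $(\phi,z)$ \emph{simple} if, for some $t_1\in(0,1)$, the point $\gamma(t_1)$ is visited only at time $t_1$. This is an open condition.

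The pair is simple unless the orbit of $z$ has a period less than $1$. Indeed, a geodesic cannot reverse its direction along itself. So in the absence of such a period its self-intersections are transversal, except possibly for the pair of times $\{0,1\}$, and are therefore countable.

\begin{lemma}\label{lem:span}
If $(\phi,z)$ is simple, the span of the vectors $\frac d{du}\big|_{u=0}\mathcal F_{\phi+uV}(z)$, $V\in C^\infty(M)$, contains the kernel of $dp$ at $\mathcal F_\phi(z)$.
\end{lemma}

\begin{proof}
Let $Y(t)$ solve the linearized Hamilton equations along the orbit, and let $\mathcal J$ be the Jacobi field to which it projects. Up to sign, the symplectic product of $Y(1)$ with the vector associated to $V$ is
\[
 \int_0^1\bigl(p\,dV(\mathcal J)+V\,dp(Y)\bigr)\,dt .
\]
Suppose this vanishes for all $V$ supported in a small ball about $\gamma(t_1)$, which $\gamma$ crosses in a single arc. Testing with functions $V$ that vanish on the arc shows that $\mathcal J$ is tangent to it. Thus $\mathcal J=(u_0+u_1t)\dot\gamma$ and $dp(Y)=2u_1p$. After an integration by parts, the integral becomes $u_1p\int V(\gamma(t))\,dt$, so $u_1=0$. The symplectic complement of the span is therefore contained in $\R H_p$, as required.
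\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:baire}]
Let $[z]$ denote the class of $z$ in the cosphere bundle, which has dimension $2n-1$. On the open set of simple pairs, consider the maps
\[
 (\phi,z)\mapsto([z],[\mathcal F_\phi(z)]),\qquad(\phi,z)\mapsto\mathcal F_\phi(z).
\]
The radial direction is complementary to $\ker dp$ and is tangent to $\dot N^*\Sigma$. By Lemma \ref{lem:span}, the first map is transversal to the diagonal and the second to $\dot N^*\Sigma$.

Cover the simple pairs by countably many products of an open set of functions $\phi$ and a compact set of covectors $z$, on each of which finitely many directions $V$ suffice for this transversality. On each product, the functions $\phi$ for which the maps are transversal in $z$ alone form an open set, which is dense by Thom's transversality theorem. Hence, for a residual set of $\phi$, both maps are transversal in $z$ alone at every simple pair.

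Fix such a $\phi$. Since $\dim\dot N^*\Sigma=n<2n-1$, the first map misses the diagonal at all simple pairs. A closed geodesic orthogonal to $\Sigma$, scaled to have minimal period $1$, would give a simple pair mapped into the diagonal. So no such geodesic exists. Every $(\phi,z)$ is then simple, and $\mathcal F_\phi|_{\dot N^*\Sigma}$ is transversal to $\dot N^*\Sigma$ everywhere.

The intersection is discrete, so the looping directions and looping times are countable, and Theorem \ref{thm:WX} applies. Its constant matters only when $k=1$. In that case it vanishes, as shown in \cite{Ch}; this also follows by convolving $N_\Sigma$ with $-\vartheta'$ and comparing with Lemma \ref{lem:short}(i).
\end{proof}

\section{Further problems}\label{sec:further}

\begin{enumerate}
\item \textbf{A fixed power for smooth metrics.} Does a prevalent $C^\infty$ metric satisfy $R_\Sigma=O(\lambda^{k-1-\delta})$ for some $\delta>0$? Theorem \ref{thm:smooth} does not imply this, since its measure depends on $w$. A model suggests that unitarity and positivity alone cannot decide the question. On $L^2(\R/\mathbb Z)$, consider the unitary operator $u(x)\mapsto e^{i\lambda\phi(x)}u(x+1/q)$. Its $q$th power is multiplication by $\exp(i\lambda\sum_{j=0}^{q-1}\phi(x+j/q))$. If $q\approx\lambda^\epsilon$, this is a constant up to $O(\lambda^{-\infty})$ for \emph{every} smooth $\phi$. One would have to rule out such revivals for geodesic flows.

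\item \textbf{The exponent and the regularity.} We have no matching lower bound for the exponent $(n-1)/(2\sigma+1)$, which records square-root cancellation among the tubes. The threshold $\nu_0=20n$ was chosen to keep the error terms simple and has not been optimized.

\item \textbf{Rates in the sense of Baire.} Theorem \ref{thm:baire} gives no rate. Is there any rate of improvement that holds on a residual set of smooth metrics? The corresponding discussion in \cite{CG2} suggests that there is not.
\end{enumerate}

\begin{thebibliography}{KWX}

\bibitem[BG]{BG} R. G. Bettiol and R. Giamb\`o, \emph{Genericity of nondegenerate geodesics with general boundary conditions}, arXiv:0910.4175.

\bibitem[BCS]{BCS} F. Bro\'ci\'c, D. Cant and E. Shelukhin, \emph{The chord conjecture for conormal bundles}, arXiv:2401.08842.

\bibitem[CG1]{CG1} Y. Canzani and J. Galkowski, \emph{Weyl remainders: an application of geodesic beams}, Invent. Math. 232 (2023).

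\bibitem[CG2]{CG2} Y. Canzani and J. Galkowski, \emph{Logarithmic improvements in the Weyl law and exponential bounds on the number of closed geodesics are predominant}, arXiv:2204.11921.

\bibitem[CJT]{CJT} Y. Canzani, D. Jakobson and J. Toth, \emph{On the distribution of perturbations of propagated Schr\"odinger eigenfunctions}, J. Spectr. Theory 4 (2014).

\bibitem[CJW]{CJW} Y. Canzani, D. Jakobson and I. Wigman, \emph{Scalar curvature and $Q$-curvature of random metrics}, J. Geom. Anal. 24 (2014).

\bibitem[Ch]{Ch} M. S. Chang, \emph{Refinements to the Kuznetsov formula for Laplace--Beltrami operators}, arXiv:2607.14261.

\bibitem[DG]{DG} J. J. Duistermaat and V. W. Guillemin, \emph{The spectrum of positive elliptic operators and periodic bicharacteristics}, Invent. Math. 29 (1975).

\bibitem[EKY]{EKY} L. Erd\H{o}s, A. Knowles and H.-T. Yau, \emph{Averaging fluctuations in resolvents of random band matrices}, Ann. Henri Poincar\'e 14 (2013).

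\bibitem[ET]{ET} S. Eswarathasan and J. Toth, \emph{Averaged pointwise bounds for deformations of Schr\"odinger eigenfunctions}, Ann. Henri Poincar\'e 14 (2013).

\bibitem[H]{H} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators}, vols. I and III, Springer.

\bibitem[HSY]{HSY} B. R. Hunt, T. Sauer and J. A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem[IV]{IV} M. Ingremeau and M. Vogel, \emph{Improved $L^\infty$ bounds for eigenfunctions under random perturbations in negative curvature}, arXiv:2403.13739.

\bibitem[KWX]{KWX} V. Kaloshin, E. L. Wyman and Y. Xi, \emph{Kuznecov remainders and generic metrics}, arXiv:2507.06887.

\bibitem[Ll]{Ll} P. Lloyd, \emph{Exactly solvable model of electronic states in a three-dimensional disordered Hamiltonian: non-existence of localized states}, J. Phys. C 2 (1969).

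\bibitem[So]{So} C. D. Sogge, \emph{Fourier Integrals in Classical Analysis}, 2nd ed., Cambridge University Press, 2017.

\bibitem[SZ]{SZ} C. D. Sogge and S. Zelditch, \emph{Riemannian manifolds with maximal eigenfunction growth}, Duke Math. J. 114 (2002).

\bibitem[We]{We} F. Wegner, \emph{Bounds on the density of states in disordered systems}, Z. Phys. B 44 (1981).

\bibitem[WX]{WX} E. L. Wyman and Y. Xi, \emph{A two term Kuznecov sum formula}, Comm. Math. Phys. 401 (2023).

\bibitem[Z]{Z} S. Zelditch, \emph{Kuznecov sum formulae and Szeg\H{o} limit formulae on manifolds}, Comm. Partial Differential Equations 17 (1992).

\end{thebibliography}

\end{document}
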